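\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Santal\'o inequality for log-concave measures]{The Blaschke-Santal\'o inequality for log-concave measures}
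\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\mu(K)\mu(K^\circ)\leq \mu(B)^2$ for every even log-concave measure $\mu$ on $\R^n$ and every symmetric convex body $K$, where $B$ is the Euclidean unit ball.
This answers a question posed by Cordero-Erausquin in 2002.
A body maximizing the product carries a homogeneous optimal transport map, and we use this map to show that the maximal value is monotone along a diffusion of the measure.
\end{abstract}
\maketitle

\section{Introduction}

The Blaschke-Santal\'o inequality states that an origin-symmetric convex body $K\subset\R^n$ and its polar $K^\circ$ satisfy $|K||K^\circ|\leq |B|^2$, where $B$ is the Euclidean unit ball.
It is one of the basic affine isoperimetric inequalities.
Its functional forms, due to Ball \cite{Ball}, Artstein-Avidan-Klartag-Milman \cite{AKM} and Fradelizi-Meyer \cite{FM}, link it to concentration of measure and to transport-entropy inequalities.
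Much less is known when volume is replaced by another measure.
In 2002, Cordero-Erausquin \cite{CE} asked whether
\begin{equation}\label{eqn:conj}
\mu(K)\,\mu(K^\circ)\leq \mu(B)^2
\end{equation}
holds for every even log-concave measure $\mu$ and every symmetric convex body $K$.
For the uniform measure on a second symmetric convex body $T$, the question is whether
\begin{equation}\label{eqn:sections}
|K\cap T|\,|K^\circ\cap T|\leq |B\cap T|^2.
\end{equation}

Inequality~\eqref{eqn:conj} has been established under additional symmetry assumptions.
Cordero-Erausquin \cite{CE} proved it by complex interpolation when the data are invariant under the circle action on $\mathbb{C}^m$.
Fradelizi-Meyer \cite{FM} treated rotationally invariant measures, and the case where $\mu$ and $K$ are both unconditional.
Fradelizi-Gozlan-Sadeghi-Zugmeyer \cite{FGSZ} extended the latter to unconditional $\mu$ and arbitrary symmetric $K$.
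For a general even log-concave $\mu$, Klartag \cite{Klartag} used Caffarelli's contraction theorem \cite{Caffarelli} to obtain the Gaussian analogue
\begin{equation}\label{eqn:Klartag}
\int e^{-f}\,d\mu\int e^{-f^*}\,d\mu\leq\left(\int e^{-|x|^2/2}\,d\mu\right)^2,
\end{equation}
where $f$ is even and $f^*$ is its Legendre transform.
Since $\mu$ is not homogeneous, the usual passage from functions back to sets is not available.

The question is also related to the (B)-conjecture.
When $K$ is an ellipsoid, \eqref{eqn:sections} follows from a theorem of Cordero-Erausquin and Rotem \cite{CR}.
The logarithmic Brunn-Minkowski inequality, announced in the recent preprint \cite{logBM}, bounds the left side of~\eqref{eqn:conj} by $\mu(W)^2$, where $W$ is the Wulff shape of the geometric mean of the support functions of $K$ and $K^\circ$.
The body $W$ contains $B$ and is in general larger, so this bound falls short of~\eqref{eqn:conj}.
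To our knowledge the general case of~\eqref{eqn:conj} has remained open.

The purpose of this paper is to prove~\eqref{eqn:conj}.
Throughout, a \emph{log-concave measure} is a measure $d\mu=e^{-V}dx$, possibly of infinite mass, where $V:\R^n\to(-\infty,+\infty]$ is convex, lower semicontinuous, and finite on some open set.
Central symmetry can be replaced by any symmetry which singles out the origin.

\begin{defn}
A closed subgroup $G\subset O(n)$ is \emph{centering} if the origin is its only fixed point.
The measure $e^{-V}dx$ is \emph{$G$-invariant} if $V$ is.
\end{defn}

The main example is $G=\{\pm I\}$, and another is the symmetry group of a regular simplex.

\begin{theorem}\label{thm:main}
Let $G$ be centering, and let $d\mu=e^{-V}dx$ be a $G$-invariant log-concave measure on $\R^n$.
Then every $G$-invariant convex body $K$ satisfies
\[
\mu(K)\,\mu(K^\circ)\leq\mu(B)^2.
\]
If $V$ is finite and strictly convex, then equality holds only for $K=B$.
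\end{theorem}

\begin{remark}
The last statement needs some hypothesis on $V$, since every centered ellipsoid gives equality for Lebesgue measure.
We do not classify the equality cases in general.
The inequality also holds for an invariant measure with a log-concave density on a proper subspace $E$, because $K^\circ\cap E$ lies in the polar of $K\cap E$ taken within $E$.
\end{remark}

Our second result is the functional form of Theorem~\ref{thm:main}.
Taking $\rho(s)=e^{-s/2}$ recovers~\eqref{eqn:Klartag}.

\begin{theorem}\label{thm:functional}
Let $G$ and $\mu$ be as in Theorem~\ref{thm:main}, and let $\rho:(0,\infty)\to[0,\infty)$ be non-increasing.
Suppose $f_1,f_2:\R^n\to[0,\infty)$ are $G$-invariant Borel functions with $f_1(x)f_2(y)\leq\rho(\la x,y\rg)^2$ whenever $\la x,y\rg>0$.
Then, with the convention $0\cdot\infty=0$,
\[
\int f_1\,d\mu\int f_2\,d\mu\leq\left(\int\rho(|x|^2)\,d\mu\right)^2.
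\]
\end{theorem}

As a consequence, \eqref{eqn:conj} holds well outside the log-concave class, for instance after multiplying $\mu$ by $(1+|x|^2)^{-\beta}$ with $\beta>0$; see Corollary~\ref{cor:radial}.

Our approach comes from the work of Collins-Firester-Tong \cite{CFT} on homogeneous optimal transport maps between oblique cones, which builds on Collins-Tong-Yau \cite{CTY}.
The two terms in their energy are the weighted volumes of a convex set and of its polar; see also \cite{CFT2}.
They prove that almost extremal sets form a compact family, and they identify the first variation at an extremal set with an optimal transport equation.
In \cite{CFT} this is a way to construct transport maps.
We use it in the other direction, to estimate the extremal value
\[
\Psi(\mu):=\sup_K\,\mu(K)\,\mu(K^\circ).
\]

Let us describe the argument.
The transport equation at a maximizer $K$ couples $\p K$ with $\p K^\circ$ along the set $\{\la x,y\rg=1\}$.
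In the language of \cite{CFT}, this is the set where the links $K$ and $-K^\circ$ fail to be strongly oblique.
Put $a(x)=I-x\otimes x$.
For any convex function $\psi$, the vector field $X=a\nabla\psi$ satisfies
\begin{equation}\label{eqn:oblique}
\la X(x),y\rg+\la x,X(y)\rg=-\la x-y,\nabla\psi(x)-\nabla\psi(y)\rg\leq0
\qquad\text{when }\la x,y\rg=1.
\end{equation}
Integrating~\eqref{eqn:oblique} against the coupling shows that $\Psi$ does not decrease along a family of log-concave densities $g_t$ with
\begin{equation}\label{eqn:super}
\p_tg\geq\dv(a\nabla g)\qquad\text{on }\R^n.
\end{equation}
Inside $B$, equality in~\eqref{eqn:super} is the classical Jacobi diffusion.
It conserves the mass of $B$ and converges to a constant, and we show that it preserves log-concavity.
Outside $B$ the matrix $a$ is indefinite, so the equation is no longer parabolic.
The key new observation is that the largest log-concave extension of the interior solution nevertheless satisfies the inequality~\eqref{eqn:super}.
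Letting $t\to\infty$ then reduces Theorem~\ref{thm:main} to the Blaschke-Santal\'o inequality for volume.

Two other ideas have precedents.
Comparing a log-concave perturbation with a reference measure by diffusing it is the method of Kim-Milman \cite{KM}.
Nakamura-Tsuji \cite{NT} proved that the functional volume product is monotone under heat flow, although there it is the function that evolves and the measure is fixed.
The Monge-Amp\`ere equation for maximizers of weighted functional volume products was studied by Colesanti-Kolesnikov-Livshyts-Rotem \cite{CKLR}.

Section~\ref{sec:prelim} sets up the variational problem and derives the transport equation.
Section~\ref{sec:diffusion} constructs a family of measures satisfying~\eqref{eqn:super}.
Section~\ref{sec:monotone} proves the monotonicity of $\Psi$, and then Theorems~\ref{thm:main} and~\ref{thm:functional}.

\section{Preliminaries and variational framework}\label{sec:prelim}

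We fix a centering group $G$, and ``invariant'' always means $G$-invariant.
We use the following notation.
\begin{itemize}
\item $B$ is the closed unit ball. A convex body is a compact convex set with non-empty interior, and $\cK$ is the class of invariant convex bodies.
\item The polar of a set $A$ is $A^\circ=\{y:\la x,y\rg\leq1\text{ for all }x\in A\}$.
\item For symmetric matrices, $A:A'=\tr(AA')$. We identify a symmetric matrix with its bilinear form.
\item Subscripts $\xi$ denote derivatives along a constant vector $\xi$, and a dot denotes $\p_t$.
\end{itemize}
The centroid of $K\in\cK$ is fixed by $G$, so it is the origin.
In particular $0\in\operatorname{int}K$ and $K^\circ\in\cK$.
Averaging over $G$ also shows that an invariant lower semicontinuous convex function is minimized at the origin.

The following standard facts are used without proof.
\begin{itemize}
\item[(F1)] If a convex body $K$ has centroid at the origin, then $-K\subset nK$ and $|K||K^\circ|\leq|B|^2$ \cite{Schneider}.
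\item[(F2)] The distributional Hessian of a finite convex function on $\R^n$ is a Radon measure with values in non-negative matrices. At almost every point the function has a second order Taylor expansion, whose Hessian is the density of the absolutely continuous part of this measure \cite[Chapter 6]{EG}.
\item[(F3)] Let $Z$ be compact, and let $f(z,s)$ and $\p_sf(z,s)$ be continuous. Then $m(s)=\max_{z\in Z}f(z,s)$ is locally Lipschitz, and it is differentiable at $s$ if the maximizer there is unique. Wherever $m$ is differentiable, $m'(s)=\p_sf(z,s)$ for every maximizer $z$. The same holds for minima.
\item[(F4)] If measurable functions $F_1,F_2,F\geq 0$ on $(0,\infty)$ satisfy $F_1(s_1)F_2(s_2)\leq F(\sqrt{s_1s_2})^2$, then $\int F_1\int F_2\leq(\int F)^2$. This is the Pr\'ekopa-Leindler inequality in the variable $\log s$.
\end{itemize}

In the rest of this section $d\mu=g\,dx$, where $g$ is positive, invariant and locally Lipschitz, and
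\begin{equation}\label{eqn:decay}
g(x)\leq Ae^{-c|x|},\qquad\mu(B)\geq b
\end{equation}
for some constants $A,b,c>0$.
Define
\[
\cM_\mu(K):=\mu(K)\,\mu(K^\circ),\qquad\Psi(\mu):=\sup_{K\in\cK}\cM_\mu(K).
\]
Since $B^\circ=B$, we have $\Psi(\mu)\geq\mu(B)^2$.
We first show that the bodies which do at least as well as $B$ are uniformly round.

\begin{lem}\label{lem:round}
There is $R=R(n,A,b,c)$ such that every $K\in\cK$ with $\cM_\mu(K)\geq\mu(B)^2$ satisfies $R^{-1}B\subset K\subset RB$.
In particular, $\Psi(\mu)$ is attained.
\end{lem}
\begin{proof}
Let $x\in K\setminus\{0\}$.
By (F1) we have $-x/n\in K$, so $-n\leq\la x,y\rg\leq1$ for all $y\in K^\circ$.
Thus $K^\circ$ lies in a slab of width $(n+1)/|x|$.
By~\eqref{eqn:decay}, $\mu(K^\circ)\leq C/|x|$ and $\mu(K)\leq C$, where $C=C(n,A,c)$.
Hence $|x|\leq R:=C^2/b^2$.
The same argument gives $K^\circ\subset RB$, which means $R^{-1}B\subset K$.
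The invariant bodies between $R^{-1}B$ and $RB$ form a compact family in the Hausdorff metric, and $\cM_\mu$ is continuous on it.
\end{proof}

For $K\in\cK$, the outer unit normal $\nu_K$ is unique at $\cH^{n-1}$-almost every $x\in\p K$.
At such a point,
\[
T_K(x):=\frac{\nu_K(x)}{\la x,\nu_K(x)\rg}\in\p K^\circ
\]
is the only $y\in K^\circ$ with $\la x,y\rg=1$.
We equip $\p K$ with the measure
\[
d\sigma_K:=\frac{g(x)}{\mu(K)}\,\la x,\nu_K(x)\rg\,d\cH^{n-1}(x).
\]
The next proposition is the counterpart in our setting of \cite[Proposition 3.1]{CFT}.

\begin{prop}\label{prop:transport}
Let $K\in\cK$ maximize $\cM_\mu$.
Then there is a measure $\pi$ on $\p K\times\p K^\circ$ with marginals $\sigma_K$ and $\sigma_{K^\circ}$ such that
\[
\la x,y\rg=1,\qquad y=T_K(x),\qquad x=T_{K^\circ}(y)\qquad\text{for $\pi$-almost every }(x,y).
\]
\end{prop}
\begin{proof}
Let $\phi$ be an invariant continuous function on $\p K$, and consider the star-shaped sets
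\[
A_s=\{rx:x\in\p K,\ 0\leq r\leq e^{s\phi(x)}\}.
\]
In polar coordinates based on $\p K$,
\[
\mu(A_s)=\int_{\p K}\left(\int_0^{e^{s\phi(x)}}g(rx)\,r^{n-1}dr\right)\la x,\nu_K\rg\,d\cH^{n-1},
\qquad\text{so}\qquad
\frac{d}{ds}\bigg|_{s=0}\log\mu(A_s)=\int\phi\,d\sigma_K.
\]
The polar set is
\[
A_s^\circ=\{ry:y\in\p K^\circ,\ 0\leq r\leq 1/h_s(y)\},\qquad h_s(y):=\max_{x\in\p K}e^{s\phi(x)}\la x,y\rg.
\]
On $\p K^\circ$ we have $|\log h_s|\leq|s|\max|\phi|$.
For almost every $y\in\p K^\circ$, the maximum defining $h_0(y)=1$ is attained only at $T_{K^\circ}(y)$.
By (F3), $\p_sh_s(y)|_{s=0}=\phi(T_{K^\circ}(y))$.
Polar coordinates based on $\p K^\circ$ and dominated convergence now give
\[
\frac{d}{ds}\bigg|_{s=0}\log\mu(A_s^\circ)=-\int\phi\circ T_{K^\circ}\,d\sigma_{K^\circ}.
\]

The convex hull of $A_s$ belongs to $\cK$, contains $A_s$, and has polar $A_s^\circ$.
Therefore $\mu(A_s)\mu(A_s^\circ)\leq\Psi(\mu)$, with equality at $s=0$, and the two derivatives sum to zero.
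So the invariant measures $\sigma_K$ and $(T_{K^\circ})_\#\sigma_{K^\circ}$ agree on all invariant continuous functions.
Averaging over $G$ shows that they are equal.

Let $\pi$ be the image of $\sigma_{K^\circ}$ under $y\mapsto(T_{K^\circ}(y),y)$.
It has the required marginals, and it is concentrated on pairs with $\la x,y\rg=1$.
Its first marginal is absolutely continuous with respect to $\cH^{n-1}$, so $T_K(x)$ is defined and equals $y$ for $\pi$-almost every pair.
\end{proof}

\begin{remark}
Let $\varphi=\frac12\|\cdot\|_K^2$, where $\|\cdot\|_K$ is the gauge of $K$. Then $\nabla\varphi(rx)=rT_K(x)$ for $r>0$ and almost every $x\in\p K$.
Proposition~\ref{prop:transport} says that $\nabla\varphi$ is a homogeneous optimal transport map from $r^{n-1}dr\,d\sigma_K$ to $r^{n-1}dr\,d\sigma_{K^\circ}$.
We will not need any regularity of this map.
\end{remark}

Recall that $a(x)=I-x\otimes x$.

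\begin{cor}\label{cor:flux}
Let $K\in\cK$ maximize $\cM_\mu$, and let $\psi\in C^\infty(\R^n)$ be convex.
Then
\[
\frac1{\mu(K)}\int_K\dv(g\,a\nabla\psi)\,dx+\frac1{\mu(K^\circ)}\int_{K^\circ}\dv(g\,a\nabla\psi)\,dx\leq0.
\]
\end{cor}
\begin{proof}
Let $X=a\nabla\psi$.
By the divergence theorem and Proposition~\ref{prop:transport}, the left side equals
\[
\int\la X,T_K\rg\,d\sigma_K+\int\la X,T_{K^\circ}\rg\,d\sigma_{K^\circ}
=\int\big(\la X(x),y\rg+\la x,X(y)\rg\big)\,d\pi(x,y).
\]
When $\la x,y\rg=1$, we have
\[
\la X(x),y\rg=\la\nabla\psi(x),y\rg-\la x,y\rg\la\nabla\psi(x),x\rg=\la\nabla\psi(x),y-x\rg,
\]
and likewise $\la x,X(y)\rg=\la\nabla\psi(y),x-y\rg$.
This proves the identity in~\eqref{eqn:oblique}, and the integrand is non-positive because $\nabla\psi$ is monotone.
\end{proof}

\section{Diffusion of log-concave measures}\label{sec:diffusion}

In this section we construct the family of measures along which $\Psi$ will be monotone.
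We work first on $B$, with the operator
\[
Lf:=\dv(a\nabla f)=a:D^2f-(n+1)\la x,\nabla f\rg.
\]
A positive function $g=e^{-V}$ solves $\dot g=Lg$ exactly when
\begin{equation}\label{eqn:Vflow}
\dot V=\cF[V]:=a:D^2V-(n+1)\la x,\nabla V\rg-\la a\nabla V,\nabla V\rg.
\end{equation}
The operator degenerates on $\p B$ in the normal direction, and the minimum principle holds with no boundary condition.

\begin{lem}\label{lem:minimum}
Let $N\geq n-1$, and suppose $f\in C^2(B)$ attains its minimum at $x_0$.
Then $a\nabla f=0$ and $a:D^2f-N\la x,\nabla f\rg\geq0$ at $x_0$.
\end{lem}
\begin{proof}
This is clear if $|x_0|<1$, since then $a(x_0)>0$.
If $|x_0|=1$, then $a(x_0)$ is the projection onto $x_0^\perp$, and $\nabla f(x_0)=-\gamma x_0$ for some $\gamma\geq0$.
Hence $a\nabla f=0$.
For a unit vector $\tau\perp x_0$, differentiating twice along the circle $x_0\cos s+\tau\sin s$ gives $D^2f(\tau,\tau)+\gamma\geq0$.
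Summing over an orthonormal basis of $x_0^\perp$, we obtain $a:D^2f-N\la x,\nabla f\rg\geq(N-n+1)\gamma\geq0$.
\end{proof}

It will be enough to treat polynomial initial data, for which the diffusion is a linear system of ordinary differential equations.

\begin{defn}
A \emph{regular density} is an invariant polynomial $g$ such that $g>0$ and $D^2(-\log g)>0$ at every point of $B$.
\end{defn}

\begin{lem}\label{lem:flow}
Let $g_0$ be a regular density.
There is a smooth family of regular densities $g_t$, $t\geq0$, starting from $g_0$, such that
\[
\dot g_t=Lg_t,\qquad\int_Bg_t\,dx=\int_Bg_0\,dx,\qquad\lim_{t\to\infty}g_t(0)=\frac1{|B|}\int_Bg_0\,dx.
\]
\end{lem}
\begin{proof}
The operator $L$ commutes with $O(n)$ and preserves the finite dimensional space of polynomials of degree at most $\deg g_0$.
Since $a(x)x=0$ on $\p B$,
\[
\int_Bf_1Lf_2\,dx=-\int_B\la a\nabla f_1,\nabla f_2\rg\,dx.
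\]
So $L$ is symmetric and non-positive on this space, and its kernel consists of the constants.
Thus $g_t=e^{tL}g_0$ is an invariant polynomial with the same integral over $B$ as $g_0$, and it converges to its mean value.
By (F3) and Lemma~\ref{lem:minimum}, $\min_Bg_t$ is non-decreasing.
Hence $V=-\log g$ is smooth and solves~\eqref{eqn:Vflow} near $B\times[0,\infty)$.

It remains to show that
\[
\kappa(t):=\min\{V_{\xi\xi}(x,t):x\in B,\ |\xi|=1\}
\]
stays positive.
Fix $\xi$ and let $q=V_{\xi\xi}$.
We have
\begin{align*}
(a:D^2V)_{\xi\xi}&=a:D^2q-4\la x,\nabla q\rg-2q,\\
\la x,\nabla V\rg_{\xi\xi}&=\la x,\nabla q\rg+2q,\\
\la a\nabla V,\nabla V\rg_{\xi\xi}&=2\la a\nabla q,\nabla V\rg+2|\nabla V_\xi|^2-2\big(V_\xi+\la x,\nabla V_\xi\rg\big)^2-4q\la x,\nabla V\rg.
\end{align*}
Substituting into~\eqref{eqn:Vflow} and discarding the square of $V_\xi+\la x,\nabla V_\xi\rg$ gives
\[
\dot q\geq a:D^2q-(n+5)\la x,\nabla q\rg-2\la a\nabla q,\nabla V\rg-2|\nabla V_\xi|^2+\big(4\la x,\nabla V\rg-2n-4\big)q.
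\]
Let $t$ be a time at which $\kappa$ is differentiable, and let $(x,\xi)$ attain the minimum.
Then $q(\cdot,t)$ is minimized at $x$, and $\xi$ is an eigenvector of $D^2V$ there, so $\nabla V_\xi=\kappa\xi$.
By (F3) and Lemma~\ref{lem:minimum} with $N=n+5$,
\[
\kappa'\geq-2\kappa^2+\big(4\la x,\nabla V\rg-2n-4\big)\kappa.
\]
On each bounded time interval this implies $\kappa'\geq-C|\kappa|$ almost everywhere.
Since $\kappa(0)>0$, Gronwall's inequality gives $\kappa>0$.
\end{proof}

We now extend the solution to $\R^n$.
Let $V=-\log g$ be as above, and define its minimal convex extension by
\begin{equation}\label{eqn:extension}
U(x,t):=\max_{z\in B}\ell_z(x,t),\qquad\ell_z(x,t):=V(z,t)+\la\nabla V(z,t),x-z\rg.
\end{equation}
Set $d\mu_t=e^{-U(\cdot,t)}dx$.
We omit $t$ from the notation when it is fixed.

\begin{lem}\label{lem:extension}
The function $U$ is locally Lipschitz in $(x,t)$. For each $t$ it is convex and invariant, and it equals $V$ on $B$.
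Moreover:
\begin{itemize}
\item[(i)] The measures $\mu_t$ satisfy~\eqref{eqn:decay}, with uniform constants on bounded time intervals.
\item[(ii)] Let $t>0$ and suppose $U(\cdot,t)$ is differentiable at $x$. Then the maximizer $z$ in~\eqref{eqn:extension} is unique, $\dot U(x)$ exists, and
\[
\nabla U(x)=\nabla V(z),\qquad\dot U(x)=\dot V(z)+\la\nabla\dot V(z),x-z\rg.
\]
\item[(iii)] For every bounded Borel set $E$ and every $t>0$, we have $\frac{d}{dt}\mu_t(E)=-\int_E\dot U\,d\mu_t$.
\end{itemize}
\end{lem}
\begin{proof}
The first assertions follow from~\eqref{eqn:extension} and the convexity of $V$ on $B$.
Since $\nabla V(0)=0$, we have $\la z,\nabla V(z)\rg\geq\kappa(t)$ for $|z|=1$.
Taking $z=x/|x|$ when $|x|\geq1$, and $z=0$ otherwise, gives
\[
U(x,t)\geq V(0,t)+\kappa(t)(|x|-1).
\]
As $\mu_t(B)$ is constant, this proves (i).
In (ii), every maximizer $z$ satisfies $\nabla V(z)=\nabla U(x)$, and $\nabla V$ is injective on $B$.
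So $z$ is unique, and (F3) gives the formula for $\dot U$.
Finally, (ii) applies at almost every $x$, so (iii) follows by dominated convergence.
\end{proof}

In general $U$ has corners outside $B$, where $a$ has a negative eigenvalue.
The next lemma shows that the singular part of $D^2U$ still contributes with a favorable sign.
The reason is that $U$ is a maximum of planes which are tangent to it over $B$.

\begin{lem}\label{lem:singular}
For each $t$, the Radon measure $a:D^2U$ on $\R^n$ is non-negative.
\end{lem}
\begin{proof}
Write $D^2U=M\fm$, where $\fm=\Delta U$ is a non-negative measure and $M(x)$ is a non-negative matrix of trace one.
The function
\[
V^*(p):=\max_{z\in B}\big(\la z,p\rg-V(z)\big)
\]
is $1$-Lipschitz on $\R^n$, and $V^*(\nabla V(z))=\la z,\nabla V(z)\rg-V(z)$ for $z\in B$.
By Lemma~\ref{lem:extension}(ii),
\begin{equation}\label{eqn:legendre}
\la x,\nabla U\rg-U=V^*(\nabla U)\qquad\text{almost everywhere}.
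\end{equation}
The distributional derivative of the left side along $\xi$ is $\la x,M\xi\rg\fm$.
To estimate the derivative of the right side, let $\eta_\eps$ be a standard mollifier and $U_\eps=U*\eta_\eps$.
Then $V^*(\nabla U_\eps)\to V^*(\nabla U)$ in $L^1_{\rm loc}$, and almost everywhere
\[
\big|\p_\xi\big(V^*(\nabla U_\eps)\big)\big|\leq|D^2U_\eps\,\xi|\leq\big(|M\xi|\fm\big)*\eta_\eps.
\]
Letting $\eps\to0$, we find that
\[
|\la x,M(x)\xi\rg|\leq|M(x)\xi|\qquad\text{for $\fm$-almost every }x.
\]
Outside a single $\fm$-null set this holds for all rational $\xi$, and hence for all $\xi$.
At such a point write $M=\sum_i\lambda_i\,\xi_i\otimes\xi_i$, with $\lambda_i>0$ and $\xi_i$ orthonormal.
Taking $\xi=\xi_i$ gives $|\la x,\xi_i\rg|\leq1$.
Therefore $a:M=\sum_i\lambda_i\big(1-\la x,\xi_i\rg^2\big)\geq0$.
\end{proof}

We can now prove the main estimate, which is~\eqref{eqn:super} written in terms of $U$.

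\begin{prop}\label{prop:subsolution}
For each $t>0$, the inequality
\begin{equation}\label{eqn:subsolution}
\dot U\leq a:D^2U-(n+1)\la x,\nabla U\rg-\la a\nabla U,\nabla U\rg
\end{equation}
holds in the sense of Radon measures on $\R^n$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:singular}, the singular part of $a:D^2U$ is non-negative.
All other terms are locally bounded functions.
By (F2), it is therefore enough to prove~\eqref{eqn:subsolution} pointwise at each $x\notin\p B$ where $U$ has a second order Taylor expansion.
In the interior of $B$ we have equality by~\eqref{eqn:Vflow}, so assume $|x|>1$.

Let $z$ be the maximizer in~\eqref{eqn:extension}, and put
\[
\xi=x-z,\qquad p=\nabla V(z)=\nabla U(x),\qquad H=D^2V(z),\qquad S=D^2U(x).
\]
The gradient of $\ell_z(x)$ with respect to $z$ is $H\xi$, which is non-zero.
Hence
\begin{equation}\label{eqn:multiplier}
|z|=1\qquad\text{and}\qquad H\xi=\lambda z\quad\text{for some }\lambda>0.
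\end{equation}
We will express both sides of~\eqref{eqn:subsolution} through the quantity
\[
Q:=a(z):\big(H+D^2V_\xi(z)\big).
\]

We begin with the right side.
The convex function $U$ lies above $\ell_z$ and equals it at $z$ and at $x$, so it is affine on the segment between these points.
Thus $S(\xi,\xi)=0$, and since $S\geq0$ we get $S\xi=0$.
If $\tau_1,\dots,\tau_{n-1}$ is an orthonormal basis of $z^\perp$, it follows that
\begin{equation}\label{eqn:trace}
a(x):S=\tr S-S(x,x)=\tr S-S(z,z)=\sum_{i=1}^{n-1}S(\tau_i,\tau_i).
\end{equation}
Let $\tau$ be one of the $\tau_i$, and set $z_s=z\cos s+\tau\sin s\in\p B$.
Then
\[
U(x+s\tau)\geq\theta(s):=\ell_{z_s}(x+s\tau),
\]
with equality at $s=0$, so $S(\tau,\tau)\geq\theta''(0)$.
We compute
\[
\theta'(s)=\la D^2V(z_s)z_s',\,x+s\tau-z_s\rg+\la\nabla V(z_s),\tau\rg.
\]
Using $z_0'=\tau$, $z_0''=-z$ and~\eqref{eqn:multiplier}, this gives $\theta''(0)=D^2V_\xi(z)(\tau,\tau)-\lambda+H(\tau,\tau)$.
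Summing over the basis and using~\eqref{eqn:trace}, we conclude that
\begin{equation}\label{eqn:right}
\cF[U](x)\geq Q-(n-1)\lambda-(n+1)\la x,p\rg-\la a(x)p,p\rg.
\end{equation}

For the left side, Lemma~\ref{lem:extension}(ii) and~\eqref{eqn:Vflow} show that $\dot U(x)$ is obtained by applying $1+\p_\xi$ to $\cF[V]$ and evaluating at $z$.
By~\eqref{eqn:multiplier}, the three terms of $\cF[V]$ give
\begin{align*}
a:D^2V&\ \longmapsto\ Q-2H(z,\xi)=Q-2\lambda,\\
\la\,\cdot\,,\nabla V\rg&\ \longmapsto\ \la z,p\rg+\la\xi,p\rg+H(z,\xi)=\la x,p\rg+\lambda,\\
\la a\nabla V,\nabla V\rg&\ \longmapsto\ |p|^2-\la z,p\rg^2+2\lambda\la z,p\rg-2\la z,p\rg\big(\la\xi,p\rg+\lambda\big)=\la a(x)p,p\rg+\la\xi,p\rg^2.
\end{align*}
Therefore
\begin{equation}\label{eqn:left}
\dot U(x)=Q-(n+3)\lambda-(n+1)\la x,p\rg-\la a(x)p,p\rg-\la\xi,p\rg^2.
\end{equation}
Subtracting~\eqref{eqn:left} from~\eqref{eqn:right} yields
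\[
\cF[U](x)-\dot U(x)\geq4\lambda+\la\xi,p\rg^2\geq0.\qedhere
\]
\end{proof}

\section{Monotonicity of the maximal product}\label{sec:monotone}

We now combine the transport equation from Section~\ref{sec:prelim} with the diffusion from Section~\ref{sec:diffusion}.
Let $g_0$ be a regular density, and let $U$ and $\mu_t$ be defined by~\eqref{eqn:extension}.

\begin{prop}\label{prop:monotone}
The function $t\mapsto\Psi(\mu_t)$ is non-decreasing on $[0,\infty)$.
\end{prop}
\begin{proof}
Fix a bounded time interval.
By Lemmas~\ref{lem:round} and~\ref{lem:extension}(i), on this interval $\Psi(\mu_t)$ is the maximum of $\cM_{\mu_t}(K)$ over the invariant bodies with $R^{-1}B\subset K\subset RB$, for a fixed $R$.
These functions of $t$ are uniformly Lipschitz, so $\Psi(\mu_t)$ is Lipschitz.
Let $t>0$ be a point where it is differentiable, and let $K$ be a maximizer at that time.
Since $\cM_{\mu_s}(K)\leq\Psi(\mu_s)$ with equality at $s=t$, Lemma~\ref{lem:extension}(iii) gives
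\begin{equation}\label{eqn:derivative}
\frac{d}{dt}\log\Psi(\mu_t)=-\frac1{\mu_t(K)}\int_K\dot U\,d\mu_t-\frac1{\mu_t(K^\circ)}\int_{K^\circ}\dot U\,d\mu_t.
\end{equation}

We apply Corollary~\ref{cor:flux} to the smooth convex functions $U_\eps=U(\cdot,t)*\eta_\eps$.
Proposition~\ref{prop:subsolution} says that $a:D^2U\geq f\,dx$, where
\[
f:=\dot U+(n+1)\la x,\nabla U\rg+\la a\nabla U,\nabla U\rg\in L^\infty_{\rm loc}.
\]
Because $a$ is locally Lipschitz and $D^2U\geq0$, for $x\in RB$ and $\eps\leq1$ we have
\[
a(x):D^2U_\eps(x)=\int\eta_\eps(x-x')\,a(x):dD^2U(x')\geq(f*\eta_\eps)(x)-C\eps\,(\Delta U*\eta_\eps)(x).
\]
The last term tends to zero in $L^1(RB)$, since $\Delta U$ is locally finite.
Also $f*\eta_\eps\to f$ and $\nabla U_\eps\to\nabla U$ in $L^1(RB)$.
From
\[
\dv\big(e^{-U}a\nabla U_\eps\big)=e^{-U}\Big(a:D^2U_\eps-(n+1)\la x,\nabla U_\eps\rg-\la a\nabla U_\eps,\nabla U\rg\Big)
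\]
we therefore obtain, for every Borel set $E\subset RB$,
\[
\liminf_{\eps\to0}\int_E\dv\big(e^{-U}a\nabla U_\eps\big)\,dx\geq\int_E\dot U\,d\mu_t.
\]
Take $E=K$ and $E=K^\circ$.
Corollary~\ref{cor:flux}, with $g=e^{-U}$ and $\psi=U_\eps$, then shows that the right side of~\eqref{eqn:derivative} is non-negative.
\end{proof}

\begin{cor}\label{cor:regular}
For every regular density $g_0$, we have $\Psi(\mu_0)\leq\big(\int_Bg_0\,dx\big)^2$.
\end{cor}
\begin{proof}
The density of $\mu_t$ is largest at the origin, where it equals $g_t(0)$.
By Proposition~\ref{prop:monotone} and the Blaschke-Santal\'o inequality in (F1),
\[
\Psi(\mu_0)\leq\Psi(\mu_t)\leq g_t(0)^2|B|^2.
\]
Now let $t\to\infty$ and apply Lemma~\ref{lem:flow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $K\in\cK$.
Suppose first that $V$ is smooth on $\R^n$ with $D^2V>0$.
Choose polynomials $g^j$ converging to $e^{-V}$ in $C^2(B)$.
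After averaging over $G$ they are invariant, and for large $j$ they are regular densities.
The minimal convex extensions~\eqref{eqn:extension} of $-\log g^j$ converge locally uniformly to the minimal convex extension $\overline V$ of $V|_B$.
Since $\overline V\leq V$, Corollary~\ref{cor:regular} gives
\[
\mu(K)\,\mu(K^\circ)\leq\int_Ke^{-\overline V}dx\int_{K^\circ}e^{-\overline V}dx\leq\lim_{j\to\infty}\left(\int_Bg^j\,dx\right)^2=\mu(B)^2.
\]

A finite invariant convex $V$ is the locally uniform limit of $V*\eta_\eps+\eps|x|^2$, with $\eta_\eps$ radial, so the inequality holds for it as well.
For general $V$, the functions
\[
V_k(x)=\inf_y\big(V(y)+k|x-y|\big)
\]
are finite, convex, invariant and bounded below by $V(0)$, and they increase to $V$.
The inequality for $V$ follows by dominated convergence on $K$, $K^\circ$ and $B$.

Finally, suppose $V$ is finite and strictly convex, and that $K$ gives equality.
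Let
\[
\overline V(x)=\max\{V(z)+\la p,x-z\rg:z\in B,\ p\in\p V(z)\}.
\]
The maximum is taken over a compact set, so $\overline V$ is finite, convex and invariant.
It equals $V$ on $B$, and strict convexity gives $\overline V<V$ outside $B$.
The inequality for $d\overline\mu=e^{-\overline V}dx$ reads
\[
\overline\mu(K)\,\overline\mu(K^\circ)\leq\mu(B)^2=\mu(K)\,\mu(K^\circ).
\]
This forces $|K\setminus B|=|K^\circ\setminus B|=0$.
Hence $K\subset B$ and $K^\circ\subset B$, so $K=B$.
\end{proof}

The passage from sets to functions follows the level set argument of Ball \cite{Ball} and Fradelizi-Meyer \cite{FM}.

\begin{proof}[Proof of Theorem~\ref{thm:functional}]
By monotone convergence we may assume that $f_1$ and $f_2$ are bounded and have bounded support.
Fix $s_1,s_2>0$, and let $E_i=\{f_i>s_i\}$.
We claim that
\begin{equation}\label{eqn:levels}
\mu(E_1)\,\mu(E_2)\leq\mu\big(\{x\neq0:\rho(|x|^2)>\sqrt{s_1s_2}\}\big)^2.
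\end{equation}
Define $r\in[0,\infty]$ by $r^2=\sup\{s>0:\rho(s)>\sqrt{s_1s_2}\}$, where the supremum of the empty set is zero.
The hypothesis gives $\la x,y\rg\leq r^2$ on $E_1\times E_2$.
Since $\rho$ is non-increasing, the set on the right of~\eqref{eqn:levels} is the ball of radius $r$, up to a null set.

The claim is trivial if $r=\infty$ or if one of the $E_i$ is null.
Otherwise the closed convex hulls $K_i$ of $E_i$ belong to $\cK$, and $\la x,y\rg\leq r^2$ on $K_1\times K_2$.
Both hulls contain the origin in their interiors, so $r>0$ and $r^{-1}K_2\subset(r^{-1}K_1)^\circ$.
Theorem~\ref{thm:main}, applied to the body $r^{-1}K_1$ and the measure $E\mapsto\mu(rE)$, gives $\mu(K_1)\mu(K_2)\leq\mu(rB)^2$.
This proves~\eqref{eqn:levels}.
The theorem now follows from (F4) and the layer cake formula.
\end{proof}

\begin{cor}\label{cor:radial}
Let $G$ and $\mu$ be as in Theorem~\ref{thm:main}.
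Let $w:(0,\infty)\to\R$ be non-decreasing, with $s\mapsto w(e^s)$ convex, and set $d\mu_w=e^{-w(|x|)}d\mu$.
Then $\mu_w(K)\,\mu_w(K^\circ)\leq\mu_w(B)^2$ for every $K\in\cK$.
\end{cor}
\begin{proof}
If $\la x,y\rg>0$, then
\[
w(|x|)+w(|y|)\geq2w\big(\sqrt{|x||y|}\big)\geq2w\big(\sqrt{\la x,y\rg}\big).
\]
So Theorem~\ref{thm:functional} applies with $f_1=e^{-w(|x|)}\chi_{K\setminus\{0\}}$, $f_2=e^{-w(|x|)}\chi_{K^\circ\setminus\{0\}}$ and $\rho(s)=e^{-w(\sqrt s)}\chi_{(0,1]}(s)$.
\end{proof}

\end{document}
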